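\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\E{\mathsf E}
\def\Ex{\mathbb E}
\def\Pr{\mathbb P}
\def\K{\mathbb K}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}

\title{The Erd\H{o}s--Szemer\'edi conjecture and the optimal Balog--Wooley decomposition for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}Annotation.\end{center}

{\it\small
We prove that $\max\{|A+A|,|AA|\}\gg_\eps|A|^{2-\eps}$ for every finite set $A$ of monic polynomials over a field whose characteristic is zero or large in terms of $\eps$. For such sets we also find the optimal exponents in the Balog--Wooley problem: they are $7/3$ for the energies and $1/3$ for the quantities $D^+$, $D^\times$. We show that Vojta's generalized $abc$ conjecture implies the same statements for the integers.
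}

\section{Introduction}

Let $A,B$ be finite subsets of a field $\K$, and put
$$A+B=\{a+b: a\in A,\ b\in B\},\qquad AB=\{ab: a\in A,\ b\in B\}.$$
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that sets of integers satisfy
\begin{equation}\label{f:ES}
\max\{|A+A|,|AA|\}\gg_\eps|A|^{2-\eps}.
\end{equation}
For real sets the exponent $4/3$ of Solymosi \cite{So} has been raised in a series of papers to $135/101$, see \cite{ZWZ}. On the other hand, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} showed that (\ref{f:ES}) is false in $\R$ and in $\F_q((t))$. For integers the conjecture is open. It is known when all elements have few prime factors \cite{ZZW}, see also \cite{HRSZ}.

The classical model for the integers is a polynomial ring. In $\F_q[t]$ Bloom and Jones \cite{BJ} obtained the exponent $6/5$. In characteristic zero Croot and Hart \cite{CH} proved the following weak form of (\ref{f:ES}).

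\begin{theorem}[\cite{CH}]\label{t:CH}
There is $c>0$ such that every sufficiently large set $A\subset\mathbb C[t]$ of monic polynomials with $|AA|<|A|^{1+c}$ satisfies $|A+A|\gg|A|^2$.
\end{theorem}

They also derived the same statement for integers from a conjectural extension of Fermat's Last Theorem.

The problem has an energy form. Let $\E^+(A,B)$ and $\E^\times(A,B)$ count the solutions of $a+b=a'+b'$ and of $ab=a'b'$, where $a,a'\in A$ and $b,b'\in B$. We write $\E^+(A)=\E^+(A,A)$ and $\E^\times(A)=\E^\times(A,A)$. Following Shkredov \cite{Sh}, let $D^+(A)$ be the least $D\ge0$ such that
\begin{equation}\label{f:D}
|\{s:|A\cap(Z+s)|\ge\tau\}|\le D|A||Z|^2\tau^{-3}
\end{equation}
for all finite $Z\subset\K$ and all $\tau\ge1$. The quantity $D^\times(A)$ is defined in the same way in the group $\K^\times$.

Balog and Wooley \cite{BW} proved that every finite $A\subset\R$ has a partition $A=B\sqcup C$ with $\E^+(B),\E^\times(C)\ll_\eps|A|^{3-2/33+\eps}$, and that the exponent cannot be lower than $7/3$. Shkredov \cite{Sh} obtained $D^+(B),D^\times(C)\ll_\eps|A|^{3/5+\eps}$ and showed that this exponent cannot be lower than $1/4$. Shakan improved both upper bounds.

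\begin{theorem}[\cite{Shakan}]
Every finite $A\subset\R^\times$ has a partition $A=B\sqcup C$ with
$$\max\{\E^+(B),\E^\times(C)\}\ll_\eps|A|^{3-7/26+\eps},\qquad\max\{D^+(B),D^\times(C)\}\ll_\eps|A|^{1/2+\eps}.$$
\end{theorem}

Xue \cite{Xue} later replaced $7/26$ by $3/11$.

In this paper we obtain the optimal exponent in all three problems for polynomials. Call a set $A\subset k(t)^\times$ {\it reduced} if no two of its elements have a constant ratio. For example, every set of monic polynomials is reduced. Some condition of this kind is needed, since $k$ may contain the counterexamples of \cite{BSSZ}.

\begin{theorem}\label{t:ES}
For every $\eps>0$ there is $p_0(\eps)$ with the following property. Let $k$ be a field of characteristic zero or greater than $p_0(\eps)$. Let $A,C\subset k(t)^\times$ and $B\subset k(t)$ be nonempty sets of size at most $N$, with $A$ reduced. Then
$$\frac{|A+B|}{|B|}+\frac{|AC|}{|C|}\gg_\eps|A|N^{-\eps}.$$
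In particular, $\max\{|A+A|,|AA|\}\gg_\eps|A|^{2-\eps}$.
\end{theorem}

Nothing is assumed about the degrees or the factorizations of the elements. Over a finite field we may pass to the most popular leading coefficient. This shows that the sum--product exponent of $\F_p[t]$ tends to $2$ as $p\to\infty$.

\begin{corollary}\label{c:Fq}
If $q$ is a power of a prime $p>p_0(\eps)$, then every finite $A\subset\F_q[t]$ satisfies $\max\{|A+A|,|AA|\}\gg_\eps(|A|/q)^{2-\eps}$.
\end{corollary}

\begin{theorem}\label{t:BW}
Let $\eps>0$, and let $k$ have characteristic zero or sufficiently large in terms of $\eps$. Every finite reduced set $A\subset k(t)^\times$ has a partition $A=B\sqcup C$ with
$$\max\{\E^+(B,A),\E^\times(C,A)\}\ll_\eps|A|^{7/3+\eps},\qquad\max\{D^+(B),D^\times(C)\}\ll_\eps|A|^{1/3+\eps}.$$
Both exponents are best possible, the first one even for $\max\{\E^+(B),\E^\times(C)\}$.
\end{theorem}

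Our argument works over $\Q$ as well, except for the step that uses the derivative. That step can be replaced by the following case of Vojta's conjecture \cite[Conjecture 2.3]{V}. It corresponds to the variety $(\mathbb P^1)^m$ with the divisor on which some coordinate is $0$, $1$ or $\infty$. For $m=1$ it is the $abc$ conjecture.

\begin{conjecture}[Vojta]\label{c:V}
For all $m\ge1$ and $\eps>0$ there is a nonzero polynomial $\Phi$ in $m$ variables such that for all fractions $x_i=a_i/b_i\ne0,1$ in lowest terms with $\Phi(x_1,\dots,x_m)\neq0$,
$$\prod_{i=1}^m\max\{|a_i|,|b_i|\}\ll_{m,\eps}\rad\Big(\prod_{i=1}^ma_ib_i(a_i-b_i)\Big)^{1+\eps}.$$
\end{conjecture}

\begin{theorem}\label{t:Z}
Assume Conjecture \ref{c:V}. Then Theorems \ref{t:ES} and \ref{t:BW} hold with $\Q$ in place of $k(t)$, for every finite set $A$ of positive rationals. In particular, Conjecture \ref{c:V} implies the Erd\H{o}s--Szemer\'edi conjecture for the integers.
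\end{theorem}

Let us describe the proof. As in the work of Elekes \cite{El}, a set with few sums and few products gives a configuration of points and lines with many incidences. In Section \ref{sec:inc} we pass to a subconfiguration that maximizes an entropy functional. Its slopes turn out to have only boundedly many expansions, to any fixed order, at many of their zeros and poles. In Section \ref{sec:list} we show that there cannot be many rational functions with this property. Section \ref{sec:prelim} supplies the passage from energies to product sets.

Several ideas come from earlier work. The choice of an extremizer of an entropy functional is modelled on \cite{GGMT}. Valuations have a long history in this problem, see \cite{BC}, and entropy on the trees of valuation balls is used in \cite{ZZW}. The interpolation in Section \ref{sec:list} adapts the method of hidden derivatives, which Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} introduced for Reed--Solomon codes, see also \cite{Je}. At one point we use the logarithmic derivative as in Mason's theorem \cite{Ma}.

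\section{Notation}

Throughout, $\K$ is $k(t)$ or $\Q$. We may and do assume that $k$ is algebraically closed. A {\it place} of $\K$ is one of the valuations $v=\ord_\alpha$, $\alpha\in k$, with $\deg v=1$, or one of the valuations $v=\ord_p$, with $\deg v=\log p$. An element of $\K^\times$ is a {\it constant} if all its valuations vanish. Thus the constants of $\Q$ are $\pm1$, and sets of positive rationals are reduced.

The degree of a rational function is the larger of the degrees of its numerator and denominator. The Hasse derivatives $\partial^j$ are defined by $f(t+X)=\sum_j\partial^jf(t)X^j$.

All random variables take finitely many values, and logarithms are natural unless stated otherwise. We write $H$ for entropy and $I$ for mutual information. We write $P(X|Y)$ for the conditional probability of the observed value of $X$ given the observed value of $Y$, and put $\iota(X|Y)=-\log P(X|Y)$. Thus $\Ex\,\iota(X|Y)=H(X|Y)$. The binary entropy function $h$ satisfies
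$$2s(1-s)\le h(s)\le s\log(e/s).$$
Let $\xi$ take values in $\{0,1\}$. For any $\{0,1\}$-valued function $g$ of $Y$ and any event $\mathcal E$ determined by $Y$ we have the standard inequalities
\begin{equation}\label{f:Fano}
H(\xi|Y)\le h\big(\Pr(\xi\ne g(Y))\big),
\end{equation}
\begin{equation}\label{f:KL}
I(\xi;Y)\ge\Pr(\xi=1)\Big(\Pr(\mathcal E|\xi=1)\log\frac1{\Pr(\mathcal E)}-\log2\Big).
\end{equation}

\section{Preliminaries}\label{sec:prelim}

The next lemma is needed only for the decomposition theorem. It is a structural statement in the spirit of Bateman and Katz \cite{BK}, and it holds in any abelian group.

\begin{lemma}\label{l:sym}
Let $\gamma\in(0,1)$. There is $\omega=\omega(\gamma)$ such that the following holds for $N$ sufficiently large in terms of $\gamma$. Let $A,Z\subset\K^\times$ be nonempty, $|A|\le N$, $|Z|\le N^2$ and $\E^\times(A,Z)\ge T|Z|$, where $T\ge1$. Then there are nonempty sets $A'\subseteq A$ and $Q,R\subset\K^\times$ with $|Q|,|R|\le N^\omega$ such that
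$$|Q\cap aR|\ge N^{-\gamma}|R|\quad\text{for all }a\in A',\qquad\frac{|Q|}{|R|}\le N^\gamma\frac{|A'|^2}T.$$
\end{lemma}

\begin{proof}
In this proof logarithms and entropies are taken to the base $N$. Put $c=\lceil9/\gamma\rceil$, $b=c^2$ and $L=b^{b+1}$.

Let $T_n=\int|\widehat{1_A}|^{2n}$ be the number of solutions of $a_1\cdots a_n=a_1'\cdots a_n'$ in $A$. The function $\phi(n)=n^{-1}\log T_n$ is nondecreasing and takes values in $[0,2]$. If $\|f\|_2=1$ and $f$ is supported on at most $N^r$ points, then $|\widehat f|^2$ is a probability density bounded by $N^r$. Hence H\"older's inequality gives, for the $j$-fold multiplicative convolution,
\begin{equation}\label{f:Holder}
\|1_A^{*j}*f\|_2^2\le(N^rT_n)^{j/n},\qquad0\le j\le n.
\end{equation}
Taking $f=|Z|^{-1/2}1_Z$ and $j=1$, we get $\phi(n)\ge\log T-2/n$. Among the numbers $n=b^bL^i$, $0\le i<2L$, fix one with $\phi(Ln)\le\phi(n)+1/L$.

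Let $(X_1,\dots,X_n)$ be the left-hand side of a uniformly random solution counted by $T_n$. This sequence is exchangeable. Put $\Pi_j=X_1\cdots X_j$ and
$$G(j)=2H(X_1,\dots,X_j)-H(\Pi_j),$$
so that $G(n)=n\phi(n)$. Let $f_j$ be the square root of the distribution of $\Pi_j$. By Jensen's inequality and (\ref{f:Holder}), the latter with $Ln$ in place of $n$ and $r=n$,
\begin{align*}
G(n)-G(j)&\le2H(\Pi_j,X_{j+1},\dots,X_n)-H(\Pi_j)-H(\Pi_n)\\
&\le2\log\langle1_A^{*(n-j)}*f_j,f_n\rangle\le(n-j)(\phi(n)+2/L).
\end{align*}
It follows that $G(j)\ge j(\log T-4/b)$ for $n/b^b\le j\le n$.

The numbers $s_i=H(X_i|X_{<i})$ are nonincreasing and lie in $[0,1]$. So one of $j=n,n/b,\dots,n/b^{b-1}$ satisfies $s_{j/b}-s_j\le1/b$. By the chain rule,
$$G(j)=\sum_{i\le j}\big(2s_i-I(X_i;\Pi_j|X_{<i})\big).$$
Every term lies in $[0,2]$, so some term with $i\ge j/b$ is at least $\log T-6/b$. For this $i$ put $X=X_i$ and $W=X_{i+1}\cdots X_j$. Exchangeability gives $I(X;W|X_{<i})\le s_i-s_j\le1/b$. After conditioning on a suitable value of $X_{<i}$ we therefore have $2H(X)-I(X;XW)-cI(X;W)\ge\log T-7/c$, that is,
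\begin{equation}\label{f:XW}
H(X)+H(X,W)-H(XW)-c\big(H(X)+H(W)-H(X,W)\big)\ge\log T-7/c.
\end{equation}

Split the values of $(X,W)$ into classes according to the dyadic ranges of the four probabilities $P(X)$, $P(W)$, $P(XW)$, $P(X,W)$. The index of each range has mean $O_\gamma(\ln N)$, so the entropy of the class is $o(1)$. Consider a class of probability $\mu$ which consists of $m$ pairs, and let $A_1,R,Q$ be the sets of values of $X,W,XW$ on it. The logarithms of $|A_1|,|R|,|Q|,m$ differ from $\iota(X),\iota(W),\iota(XW),\iota(X,W)$ by at most $\log(2/\mu)$. Averaging and using (\ref{f:XW}), we find a class with
$$\frac{|A_1|m}{|Q|}\,\sigma^c\ge TN^{-8/c},\qquad\text{where }\sigma=\frac m{|A_1||R|}\le1.$$
Since $m\le|A_1||Q|$, we have $\sigma\ge N^{-3/c}$. Let $A'$ consist of those $a\in A_1$ that occur in at least $\sigma|R|/2$ pairs. Then $|A'|\ge\sigma|A_1|/2$, and
$$|Q|/|R|\le N^{8/c}\sigma^{c+1}|A_1|^2/T\le4N^{8/c}|A'|^2/T.$$
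Finally, $|Q|,|R|\le N^n$, and $n$ is bounded in terms of $\gamma$.
\end{proof}

\section{The quantity $\rho$}

Fix $\eta\in(0,1)$. The following quantity is small when there is a random variable of moderate entropy that is nearly invariant under multiplication by $X$.

\begin{definition}
For a random variable $X\in\K^\times$ put
\begin{equation}\label{f:rho}
\rho(X)=\inf\big\{I(X;Z,\Theta)+I(X;XZ,\Theta)+\eta H(Z|\Theta)\big\}.
\end{equation}
The infimum is over all $Z\in\K^\times$ and all $\Theta$, jointly distributed with $X$. We write $\rho(X|Y)$ for the average of $\rho$ over the conditional distributions of $X$ given $Y$.
\end{definition}

Clearly $\rho(aX)=\rho(X)$ for fixed $a\in\K^\times$. Replacing $Z$ by $1/Z$ gives $\rho(1/X)=\rho(X)$. Also $\rho(X|Y)\le\rho(X)$, because $(Z,\Theta)$ may be taken independent of $Y$ given $X$. The next lemma shows that $\rho$ drops substantially when we reveal a rare large deviation of a valuation.

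\begin{lemma}\label{l:rare}
Let $v$ be a place, $c\in\Z$ and $u\in\N$. Let $\xi$ be the indicator of the event $|v(X)-c|\ge u$. Put $\theta=\Pr(\xi=1)$ and $\tau=\Ex\min\{1,|v(X)-c|/u\}$. If $\theta>0$, then
$$\rho(X)-\rho(X|\xi)\ge\theta\Big(\frac14\log\frac1\tau-O_\eta(1)\Big).$$
\end{lemma}

\begin{proof}
We may assume that $c=0$ and that $\tau$ is small in terms of $\eta$. Note that $\theta\le\tau$. Choose $(Z,\Theta)$ for which the expression in (\ref{f:rho}) is at most $\rho(X)+\theta$.

Partition $\Z$ into intervals of length $u$ with an independent uniformly random offset, and include the offset in $\Theta$. This does not change the expression. The numbers $v(Z)$ and $v(XZ)$ lie in different intervals with probability $\tau$, and they always do so when $\xi=1$. Let $\mathcal I$ be the most likely interval for $v(Z)$ given $\Theta$, and put $q=\Pr(v(Z)\notin\mathcal I)$.

We claim that $q\le\sqrt\tau$. Let $\chi$ be an independent uniformly random two-colouring of the intervals that occur, and replace $\Theta$ by $(\Theta,\chi,\chi(v(Z)))$. The first term of (\ref{f:rho}) does not change. By (\ref{f:Fano}) the second grows by at most $h(\tau)$. The third decreases by $\eta H(\chi(v(Z))|\Theta,\chi)$. Two copies of $v(Z)$ that are independent given $\Theta$ receive different colours with probability at least $q/2$. Since $h(s)\ge2s(1-s)$, the decrease is at least $\eta q/2$. Hence $\eta q/2\le h(\tau)+\theta$, and the claim follows.

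Consequently both events $v(Z)\notin\mathcal I$ and $v(XZ)\notin\mathcal I$ have probability at most $2\sqrt\tau$. Given $\xi=1$, one of them has probability at least $1/2$. By (\ref{f:KL}),
$$I(\xi;Z,\Theta)+I(\xi;XZ,\Theta)\ge\theta\Big(\frac14\log\frac1\tau-2\Big).$$
Since $\xi$ is a function of $X$, the chain rule shows that the left-hand side is at most $\rho(X)+\theta-\rho(X|\xi)$.
\end{proof}

\section{Rational functions with few expansions}\label{sec:list}

\begin{proposition}\label{p:list}
For every $\delta\in(0,1)$ and every function $L:\N\to\N$ there is $M$ with the following property. Let $k$ have characteristic zero or greater than $M$. Let $n\in\N$, let $S\subset k$ with $|S|\le n$, and let $F\subset k(t)^\times$ be a finite set of functions of degree at most $n$. Suppose that each $f\in F$ has a set $S_f\subseteq S$ with $|S_f|\ge\delta n$. Suppose also that for all $\alpha\in S$ and $J\le M$, the functions $f$ with $\alpha\in S_f$ fall into at most $L(J)$ classes of the equivalence relation $\ord_\alpha(f/g-1)\ge J$. Then $|F|\le M$.
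\end{proposition}

\begin{proof}
For each $f$, either $f$ or $1/f$ is regular on at least half of $S_f$. At the cost of halving $F$ and $\delta$, we may assume that each $f$ is regular on $S_f$. Then the functions with $\alpha\in S_f$ occupy at most $L(J)$ residue classes modulo $(t-\alpha)^J$. All parameters below depend only on $\delta$ and $L$.

\medskip\noindent{\it Step 1. Interpolation.}
Put $\kappa=\lceil5/\delta\rceil$ and $J=6\kappa+1$. Choose $s$ so large that
\begin{equation}\label{f:s}
2\kappa L(J)(8\kappa J^2/s)^J(es)^{6\kappa}<1,
\end{equation}
and put $d=J+s-1$. If $n<d$, then $f$ is determined by its residue modulo $(t-\alpha)^{2d}$, so $|F|\le dL(2d)$. Thus we assume $n\ge d$.

Let $B$ be a large multiple of $2Js$. Put $h_s=\sum_{j\le s}1/j$ and $W=sB/(3h_s)$. Take variables $a_0,\dots,a_d,b_0,\dots,b_d$, and give a variable with index $j$ the weight $\max\{0,j-J+1\}$. Call the $2s$ variables of positive weight {\it heavy}. Let $\mathcal N(W)$ be the number of monomials of weight at most $W$ in the heavy variables. Comparing lattice points with volumes of simplices, we see that as $B\to\infty$ the mean degree of these monomials is asymptotic to $2h_sW/(2s+1)<B/3$, and
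$$\frac{\mathcal N(W+\kappa B)}{\mathcal N(W)}\longrightarrow\Big(1+\frac{3\kappa h_s}s\Big)^{2s}\le(es)^{6\kappa}.$$

We look for a polynomial $Q(t,a_0,\dots,b_d)$ spanned by the following monomials. The exponent of $t$ is less than $Bn$. Each of the $2J$ variables of weight zero has exponent less than $B/2J$. The heavy part has weight at most $W$ and degree at most $B$. For large $B$ there are at least
\begin{equation}\label{f:unknowns}
Bn\,(B/2J)^{2J}\,\mathcal N(W)/2
\end{equation}
such monomials. Their degree in $a_0,\dots,b_d$ is at most $2B$.

Fix $\alpha\in S$ and put $T=t-\alpha$. Let $y\in k[T]$ represent one of the at most $L(J)$ residue classes modulo $T^J$. Define
$$w_j=a_j-\sum_{i\le j}(\partial^iy)\,b_{j-i}\quad(j\le d),\qquad U_i=\sum_{j=i}^d\binom ji(-T)^{j-i}w_j\quad(i<J).$$
The second system is triangular, and solving it gives
$$w_i=\sum_{i\le j<J}c_{ij}T^{j-i}U_j+\sum_{j\ge J}c_{ij}T^{j-i}w_j\quad(i<J),\qquad c_{ij}\in k.$$
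Rewrite $Q$ in the variables $T$, $U_0,\dots,U_{J-1}$, $w_J,\dots,w_d$, $b_0,\dots,b_d$, weighted by their indices as before. Passing from the $a_j$ to the $w_j$ does not increase weights. In the last display a heavy variable comes with a power of $T$ that is at least its weight. Hence a monomial of the rewritten $Q$ in which $T$ has exponent $r$ has weight at most $W+r$.

We require the vanishing of the coefficients of all monomials in which $T$ has exponent less than $\kappa B$ and every $U_i$ has exponent less than $\kappa B/s$. Over all $\alpha$ and $y$ this gives at most
$$nL(J)\cdot\kappa B\,(\kappa B/s)^J(2B+1)^J\,\mathcal N(W+\kappa B)$$
linear conditions. By (\ref{f:s}) this is less than (\ref{f:unknowns}) when $B$ is large. So a nonzero solution $Q$ exists.

Let $f\in F$, and let $a,b$ be polynomials of degree at most $2n$ with $a=fb$. Substitute $a_j=\partial^ja$ and $b_j=\partial^jb$. For $\alpha\in S_f$ and the corresponding $y$, the polynomial $w=a-yb$ is divisible by $T^J$, and $w_j=\partial^jw$. Taylor's formula gives
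$$\sum_{j\ge i}\binom ji(-T)^{j-i}\partial^jw(t)=\partial^iw(\alpha)=0\qquad(i<J).$$
So each $U_i$ becomes divisible by $T^s$, and $Q$ becomes divisible by $T^{\kappa B}$. The resulting polynomial in $t$ has degree less than $5Bn$ and at least $\kappa B\delta n\ge5Bn$ zeros counted with multiplicity. Therefore it is zero.

\medskip\noindent{\it Step 2. A differential equation.}
Substitute $a_j=\sum_{i\le j}Y_ib_{j-i}$ in $Q$. Over the field $k(t,b_0,\dots,b_d)$ this is an invertible linear change of variables, so the result $\widetilde Q(t,Y,b)$ is nonzero.

Fix $f\in F$ with denominator $b_f$, and put $Y_i=\partial^if$. By Step 1, $\widetilde Q$ vanishes when $b_j=\partial^j(gb_f)$ for any polynomial $g$ of degree at most $d$. These vectors are the $k$-linear combinations of $d+1$ vectors whose determinant is $b_f^{d+1}\ne0$. As $k$ is infinite, $\widetilde Q$ vanishes identically in $b_0,\dots,b_d$. Let $Q_0(t,Y_0,\dots,Y_d)$ be a nonzero coefficient of $\widetilde Q$ as a polynomial in $b_0,\dots,b_d$. Writing $Q_0[f]=Q_0(t,f,\partial f,\dots,\partial^df)$, we have $Q_0[f]=0$ for all $f\in F$.

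Differentiate $Q_0$ repeatedly, each time with respect to some $Y_i$ that still occurs. The characteristic is zero or exceeds $2B$, so after at most $2B$ steps we reach a nonzero element of $k[t]$. Keeping a proportion $1/2B$ of $F$, we may therefore assume that there are a polynomial $G$ in this sequence and an index $i_0$ such that, with $G_i=\partial G/\partial Y_i$,
$$G[f]=0,\qquad G_{i_0}[f]\ne0\qquad\text{for all }f\in F.$$
The product $b_f^{2B(d+1)}G_{i_0}[f]$ is a polynomial of degree at most $B(2d+3)n$. Put $E=\lceil2B(2d+3)/\delta\rceil$ and delete from $S_f$ the points where $\ord_\alpha G_{i_0}[f]>E$. At least $\delta n/2$ points remain.

\medskip\noindent{\it Step 3. Few orders of contact.}
Fix $f\in F$ and $\alpha\in S_f$. Put $\nu=\min_i(\ord_\alpha G_i[f]-i)$, so that $\nu\le E$. Let $g\in F$, $g\neq f$, and suppose that $j=\ord_\alpha(g-f)>E+2d$. Then
$$0=G[g]-G[f]=\sum_{i\le d}G_i[f]\,\partial^i(g-f)+O(T^{2(j-d)}),\qquad2(j-d)>j+\nu.$$
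The coefficient of $T^{j+\nu}$ gives $\sum_{i\le d}c_i\binom ji=0$, where the $c_i\in k$ are not all zero and depend only on $f$ and $\alpha$. This equation has at most $d$ solutions $j\le M$. So $\ord_\alpha(g-f)$ takes fewer than $r=E+3d+2$ values in $[0,M]$ as $g$ runs over $F$.

\medskip\noindent{\it Step 4. Counting.}
Put $J_1=1$, $\theta_i=\delta/(8rL(J_i))$ and $J_{i+1}=J_i+\lceil32r/(\delta\theta_i)\rceil$ for $i\le r$. For $\alpha\in S_f$ let
$$N_i(f,\alpha)=|\{g\in F:\alpha\in S_g,\ \ord_\alpha(g-f)\ge J_i\}|.$$
There are at least $\delta n|F|/2$ pairs $(f,\alpha)$. At most $nL(J_i)\theta_i|F|=\delta n|F|/8r$ of them have $N_i<\theta_i|F|$. A difference $g-f\ne0$ has at most $2n$ zeros, so
$$\sum_{f,\alpha}(N_{i+1}-1)\le2n|F|^2/J_{i+1}.$$
Hence at most $\delta n|F|/8r$ pairs have $N_{i+1}\ge1+\theta_i|F|/2$. Some pair avoids all these exceptions for $i\le r$. If $|F|\ge2/\min_i\theta_i$, then $N_1>N_2>\dots>N_{r+1}$ for this pair. This contradicts Step 3 once $M\ge J_{r+1}$.
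\end{proof}

\section{An incidence theorem}\label{sec:inc}

A {\it random incidence} is a random pair $(z,\ell)$, where $z=(x,y)\in\K^2$ and $\ell$ is a line through $z$ with slope $\la\in\K^\times$. We require that distinct lines that occur with the same point have slopes with a nonconstant ratio. Put
$$\Psi=\Ex\min\{\iota(z|\ell),\iota(\ell|z)\}-\eta H(z,\ell)-16\rho(\la|z).$$

\begin{theorem}\label{t:inc}
Let $\K=k(t)$, where the characteristic is zero or sufficiently large in terms of $\eta$. Then $\Psi\le O_\eta(1)$ for every random incidence. If Conjecture \ref{c:V} holds, the same is true for $\K=\Q$.
\end{theorem}

We first extract the arithmetic content of a large value of $\Psi$. This part is unconditional for both fields.

\begin{proposition}\label{p:str}
There are $R\in\N$ and $L:\N\to\N$, depending only on $\eta$, with the following property. Let $M\in\N$, and suppose that some random incidence has $\Psi$ sufficiently large in terms of $\eta$ and $M$. Then there exist a finite nonempty set $S$ of places, integers $u_v\ge1$ and $c_v$ for $v\in S$, and a reduced set $F$ of $M$ elements such that, with
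$$n=\sum_{v\in S}u_v\deg v,\qquad\pi(v)=\frac{u_v\deg v}n,\qquad d_v(f)=\frac{|v(f)-c_v|}{u_v},$$
all distinct $f,g\in F$ satisfy
\begin{enumerate}
\item[(i)] $v(f/g)=0$ for $v\notin S$;
\item[(ii)] $\sum_v\pi(v)d_v(f)^{3/2}\le R$;
\item[(iii)] $\pi\{v:d_v(f)\ge1/R,\ v(f/g-1)\ge u_v\}\ge1/R$.
\end{enumerate}
Moreover, for $v\in S$ and $J\le M$ there are sets $\mathcal L_v(J)\subset\K^\times$ of size at most $L(J)$ as follows. Call $f$ {\rm $J$-listed at $v$} if $v(f/\zeta-1)\ge Ju_v$ for some $\zeta\in\mathcal L_v(J)$. Then for all $f\in F$ and $J\le M$,
\begin{enumerate}
\item[(iv)] $\pi\{v:d_v(f)\ge1/J,\ f\text{ is not $J$-listed at }v\}\le2^{-J}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implied constants depend only on $\eta$. We may assume that $M$ is large in terms of $\eta$.

\medskip\noindent{\it Step 1. An extremal distribution.}
Among the finitely many events for $(z,\ell)$, condition on one that maximizes $\Psi$. Then no further conditioning increases $\Psi$.

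Let $\xi$ be a function of $(z,\ell)$. Conditioning on $\xi$ lowers $\iota(z|\ell)$ by $\iota(\xi|\ell)$ and lowers $\iota(\ell|z)$ by $\iota(\xi|z)$. So the average of $\Psi$ over the values of $\xi$ is at least
\begin{equation}\label{f:avg}
\Psi-H(\xi|z)-H(\xi|\ell)+\eta H(\xi)+16\big(\rho(\la|z)-\rho(\la|z,\xi)\big).
\end{equation}
By extremality,
\begin{equation}\label{f:star}
\eta H(\xi)+16\big(\rho(\la|z)-\rho(\la|z,\xi)\big)\le H(\xi|z)+H(\xi|\ell).
\end{equation}
Recall that the term with $\rho$ is nonnegative. Next, suppose that conditioning on an event $\mathcal E$ gives the functional a value at most $s<\Psi$. Applying (\ref{f:avg}) to the indicator of $\mathcal E$, we get
\begin{equation}\label{f:small}
\Pr(\mathcal E)\le2/(\Psi-s).
\end{equation}
On an event $x=x_0$ the line determines the point, so $\Pr(x=x_0)\le2/\Psi$.

Let $S$ be the set of places at which $v(\la)$ is not constant. It is nonempty, since otherwise $z$ would determine $\ell$ and $\Psi\le0$. In Steps 2--4 we fix $v\in S$.

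\medskip\noindent{\it Step 2. The valuation of the slope has a single scale.}
Let $c\in\Z$ be a median of $v(\la)$, and put $\theta(j)=\Pr(|v(\la)-c|\ge j)$. Choose $u=u_v\in\N$ that maximizes $u^2\theta(u)$, and put $\theta=\theta(u)>0$.

Let $\xi$ be the indicator of $|v(\la)-c|\ge u$. Let $\theta_z$ and $\tau_z$ be the quantities of Lemma \ref{l:rare} for the distribution of $\la$ given $z$. Since $H(\xi|\ell)=0$, that lemma and (\ref{f:star}) give
$$\eta\theta\log\frac1\theta\le\Ex\Big[\theta_z\log\frac e{\theta_z}-4\theta_z\log\frac1{\tau_z}\Big]+O(\theta)=\Ex\,\theta_z\log\frac{\tau_z^4}{\theta_z}+O(\theta)\le\Ex\,\tau_z^4+O(\theta).$$
By Jensen's inequality and the bound $\theta(j)\le\theta u^2/j^2$,
$$\Ex\,\tau_z^4\le\Ex\min\{1,|v(\la)-c|/u\}^4\le\sum_{j\le u}4j^3u^{-4}\theta(j)\le4\theta.$$
Therefore $\theta\gg1$.

Let $c_v(z)\in\Z$ be a median of $v(\la)$ given $z$, and put $d_v=|v(\la)-c_v(z)|/u$. We claim that
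\begin{equation}\label{f:moments}
\Ex\,d_v^{3/2}\ll1,\qquad\Ex\min\{1,d_v\}\ge\delta
\end{equation}
for some $\delta=\delta(\eta)>0$. We have $\Pr(|c_v(z)-c|\ge j)\le2\theta(j)$. Hence $\Pr(d_v\ge r)\le12/r^2$ for all $r>0$, and the first bound follows.

For the second, we may suppose by symmetry that $\Pr(v(\la)\ge c+u)\ge\theta/2$. For $c\le j<c+u$ the indicator of $v(\la)\le j$ has entropy $\gg1$. By (\ref{f:star}) its entropy given $z$ is also $\gg1$. So by (\ref{f:Fano}) it differs from the indicator of $c_v(z)\le j$ with probability $\gg1$. Summing over $j$ gives the second bound.

\medskip\noindent{\it Step 3. Comparison of balls.}
Let $(z',\ell')$ be an independent copy of $(z,\ell)$, with $z'=(x',y')$. For a fixed incidence $(z,\ell)$ and $a\in\Z$ put
$$m_0(a)=\Pr(v(x'-x)\ge a\,|\,\ell'=\ell),\quad m_1(a)=\Pr(v(x'-x)\ge a),\quad m_2(a)=\Pr(v(y'-y)\ge a).$$
The functions $m_1$ and $m_2$ depend only on $z$. Given a nondecreasing function $\varphi:(0,1]\to(0,1]$, call the incidence {\it regular} if for every $a$ any two numbers $m,m'$ among
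$$m_0(a),\qquad m_1(a),\qquad m_2(a+v(\la))$$
satisfy $m'\ge\varphi(m)$. We claim that for every $\eps>0$ there is $\varphi$, depending only on $\eps$ and $\eta$, such that the incidence is regular with probability at least $1-\eps$.

Let $0<\beta<\alpha<1$. We regard the balls for $v$ as subsets of the support of $x$, so that any two are nested or disjoint. Each ball has a global mass, and also an $\ell$-mass, which is its conditional probability given $\ell$.

For a fixed $\ell$, consider the balls of global mass at least $\alpha$ and $\ell$-mass at most $\beta$. At most $1/\alpha$ of them are maximal. So $x$ lies in such a ball with probability at most $\beta/\alpha$.

Conversely, let $\mu$ be the probability that $x$ lies in a ball of global mass at most $\beta$ and $\ell$-mass at least $\alpha$. On this event let $\xi$ be the largest ball that contains $x$ and has global mass at most $\beta$. Elsewhere let $\xi$ take a fixed extra value. Then
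$$H(\xi)\ge\mu\log\frac1\beta,\qquad H(\xi|z)\le h(\mu),\qquad H(\xi|\ell)\le h(\mu)+\mu\log\frac1\alpha.$$
Now (\ref{f:star}) gives $\mu^2\le e^2\beta^\eta/\alpha$.

Both estimates hold for $y$ as well. On the line $\ell$ the conditions $v(x'-x)\ge a$ and $v(y'-y)\ge a+v(\la)$ are the same. Take $\alpha=2^{-j}$ with $\beta=\beta_j$ sufficiently small, and sum the exceptional probabilities over $j\ge1$. This compares $m_0(a)$ with each of the other two numbers in both directions, and the claim follows.

\medskip\noindent{\it Step 4. The lists.}
Fix $J\in\N$ and $\eps>0$, and take $\varphi$ from Step 3, with $\varphi(s)\le s$. Call an incidence {\it useful} if it is regular, $d_v\ge1/J$, and the probability of irregularity given its point is less than $1/2$. The probability that $d_v\ge1/J$ and the incidence is not useful is at most $3\eps$.

Let $(z,\ell)$ be useful. Since $c_v(z)$ is a median, there are two regular incidences at $z$ whose slopes satisfy $v(\la_2)=v(\la_1)+g$ with $g\ge u/J$. For every $a$,
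\begin{equation}\label{f:double}
m_1(a+g)\ge\varphi\big(m_2(a+g+v(\la_1))\big)=\varphi\big(m_2(a+v(\la_2))\big)\ge\varphi(\varphi(m_1(a))).
\end{equation}

Now let $\ell$ be a line on which the useful incidences have conditional probability at least $\eps$. The useful incidences on all other lines have total probability at most $\eps$. If $\ell$ had only one useful point, regularity would give $\Pr(x'=x)\ge\varphi(\eps)$ at that point. By Step 1 this is impossible when $\Psi>2/\varphi(\eps)$.

So we can choose two useful points $(x_1,y_1)$, $(x_2,y_2)$ on $\ell$ with $a=v(x_1-x_2)$ minimal. At both points $m_0(a)\ge\eps$. Apply (\ref{f:double}) $J^2$ times. At both points we obtain
$$m_1(a+Ju)\ge\beta,\qquad m_2(a+Ju+v(\la))\ge\beta,$$
where $\beta$ is the $(2J^2+2)$-fold iterate of $\varphi$ at $\eps$.

Choose one element in each minimal ball of global mass at least $\beta$. This gives a set $\mathcal X$ of at most $1/\beta$ elements that meets every ball of mass at least $\beta$. Define $\mathcal Y$ in the same way for $y$. Then there are $\tilde x_i\in\mathcal X$ and $\tilde y_i\in\mathcal Y$ with
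$$v(\tilde x_i-x_i)\ge v(x_1-x_2)+Ju,\qquad v(\tilde y_i-y_i)\ge v(y_1-y_2)+Ju\qquad(i=1,2).$$
Hence $\zeta=(\tilde y_1-\tilde y_2)/(\tilde x_1-\tilde x_2)$ satisfies $v(\la/\zeta-1)\ge Ju$. Let $\mathcal L_v(J)$ consist of all nonzero quotients of this form. There are at most $\beta^{-4}$ of them, and
\begin{equation}\label{f:listed}
\Pr(d_v\ge1/J\text{ and $\la$ is not $J$-listed at }v)\le4\eps.
\end{equation}
We take $\eps=\delta4^{-J}/32$. This defines $L(J)$ for every $J$ in terms of $\eta$ alone. If $\Psi$ is large, then (\ref{f:listed}) holds for all $J\le M$.

\medskip\noindent{\it Step 5. The choice of $F$.}
Average (\ref{f:moments}) over $v$ with the weights $\pi(v)$. With probability at least $\delta/2$ the incidence satisfies $\pi\{v:d_v\ge\delta/4\}\ge\delta/4$. By Markov's inequality, the bound $\sum_v\pi(v)d_v^{3/2}\le R_0$ fails with probability at most $\delta/8$, for a suitable integer $R_0=R_0(\eta)\ge8/\delta$. By (\ref{f:listed}), the inequality in (iv) fails for some $J\le M$ with probability at most $\delta/8$.

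So the event $\mathcal E$ on which all these conditions hold has probability at least $\delta/4$. If every point had fewer than $M'$ incidences in $\mathcal E$, then (\ref{f:small}) would apply with $s=\log M'$. Thus for any $M'$ and sufficiently large $\Psi$, some point $z$ has $M'$ incidences in $\mathcal E$. Put $c_v=c_v(z)$. The corresponding slopes form a reduced set $F'$ satisfying (i), (ii) and (iv).

It remains to secure (iii). For $f\in F'$ let $T_f$ be the set of $v$ at which $d_v(f)\ge1/R_0$ and $f$ is $R_0$-listed. Then $\pi(T_f)\ge1/R_0$. Put $R=2R_0^2L(R_0)$. For any $R$ elements of $F'$ the Cauchy--Schwarz inequality gives
$$\sum_{f,g}\pi\{v\in T_f\cap T_g:v(f/g-1)\ge u_v\}\ge\frac{R^2}{R_0^2L(R_0)}=2R.$$
The diagonal contributes at most $R$, so some pair $f\ne g$ contributes at least $1/R$. If $M'$ is large, Ramsey's theorem gives $M$ elements of $F'$ in which every pair does so.
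\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inc}]
Suppose that $\Psi$ is large, and apply Proposition \ref{p:str} with $M$ large in terms of $\eta$. By (i) and (ii),
\begin{equation}\label{f:height}
\sum_v|v(f/g)|\deg v\le2Rn\qquad\text{for all }f,g\in F.
\end{equation}

\medskip\noindent{\it The case $\K=\Q$.}
Apply Conjecture \ref{c:V} with $m=3R$ and $\eps=1/(2mR)$. Fix $f_0\in F$. Since $M$ is large, we can choose $f_1,\dots,f_m\in F\setminus\{f_0\}$ so that $\Phi$ does not vanish at the point with coordinates $x_i=f_i/f_0=a_i/b_i$. Put $h_i=\log\max\{|a_i|,|b_i|\}$. By (\ref{f:height}), $h_i\le2Rn$.

All prime factors of $a_ib_i$ lie in $S$. By (iii), the primes of $S$ contribute at least $n/R$ to $\log|a_i-b_i|$. Hence the logarithm of the radical in Conjecture \ref{c:V} is at most
$$n+\sum_i(h_i+\log2-n/R)=\sum_ih_i-2n+m\log2.$$
The conjecture gives $2n\le\eps\sum_ih_i+O_\eta(1)\le n+O_\eta(1)$. So $n$ is bounded. By (\ref{f:height}) there are then only boundedly many possible ratios $f/f_0$, which contradicts the choice of $M$.

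\medskip\noindent{\it The case $\K=k(t)$.}
For distinct $f,g\in F$ write $f/g=\mu^q$ with $\mu'\ne0$. Here $q=q(f,g)$ is $1$ in characteristic zero, and a power of the characteristic otherwise. We claim that there is $\eps=\eps(R)\in(0,1/2R]$ such that
\begin{equation}\label{f:claim}
|\{v\in S:u_v\ge\eps q,\ d_v(f_*)\ge\eps/2\}|\ge\eps n/q\qquad\text{for }f_*=f\text{ or }f_*=g.
\end{equation}

Let $\mathcal A$ be the set of places in (iii), so that $\sum_{v\in\mathcal A}u_v\ge n/R$. On $\mathcal A$ we have $v(\mu-1)\ge u_v/q>0$. Hence $|\mathcal A|\le\deg\mu\le2Rn/q$. For small $\eps$ the places with $u_v<\eps q$ therefore contribute at most $n/3R$ to the sum. If the places with $\eps q\le u_v<2q$ contribute at least $n/3R$, then there are at least $n/(6Rq)$ of them, and (\ref{f:claim}) holds for $f$.

Otherwise the places with $u_v\ge2q$ contribute at least $n/3R$. At such a place $\mu'/\mu$ vanishes to order at least $u_v/2q$. So $\mu'/\mu$ has at least $n/(6Rq)$ zeros. It vanishes at infinity, and its poles are simple and lie among the zeros and poles of $\mu$. Thus at least $n/(6Rq)$ places satisfy $v(\mu)\neq0$. At each of them
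$$\max\{d_v(f),d_v(g)\}\ge q/2u_v.$$
At most $\eps n/q$ of these places have $u_v>q/\eps$. Each of them with $u_v<\eps q$ contributes at least $q/(3\sqrt\eps)$ to
$$\sum_vu_v\big(d_v(f)^{3/2}+d_v(g)^{3/2}\big)\le2Rn,$$
so there are at most $6R\sqrt\eps\,n/q$ of those. For small $\eps$ at least $n/(12Rq)$ places remain, and (\ref{f:claim}) follows.

Summing over the possible values of $q$ gives $\sum_qq\,|\{v:u_v\ge\eps q\}|\le2n/\eps$. So by (\ref{f:claim}) the function $q(f,g)$ takes at most $2/\eps^2$ values. By Ramsey's theorem we pass to a large subset of $F$ on which it has a single value $q$. After discarding at most one element, every remaining $f$ satisfies the inequality in (\ref{f:claim}).

Fix $f_0$ in this subset and put $\mu_f=(f/f_0)^{1/q}\in k(t)$. These functions are distinct. Put $n_0=\lfloor n/\eps q\rfloor$ and $S_0=\{v\in S:u_v\ge\eps q\}$. Then $\deg\mu_f\le n_0$ and $1\le|S_0|\le n_0$.

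Choose an integer $J_0\ge2/\eps$ with $2^{1-J_0}\le\eps^2/2$. Let $S_f$ consist of the places counted in (\ref{f:claim}) for $f$ at which $f$ is $J$-listed for all $J_0\le J\le M$. By (iv),
$$|S_f|\ge\frac{\eps n}q-2^{1-J_0}\frac n{\eps q}\ge\frac{\eps^2}2n_0.$$
If $f$ and $g$ are $J$-listed at $v\in S_0$ by the same element $\zeta$, then $v(\mu_f/\mu_g-1)\ge Ju_v/q\ge\eps J$. Hence the functions $\mu_f$ satisfy the hypotheses of Proposition \ref{p:list}, with $\delta=\eps^2/2$ and the function $J\mapsto L(\max\{J_0,\lceil J/\eps\rceil\})$. Their number is therefore bounded in terms of $\eta$, which contradicts the choice of $M$.
\end{proof}

\section{The proof of Theorems \ref{t:ES}, \ref{t:BW} and \ref{t:Z}}

In this section either $\K=k(t)$, with characteristic zero or sufficiently large in terms of the parameters, or $\K=\Q$ and Conjecture \ref{c:V} is assumed. Thus Theorem \ref{t:Z} is proved together with the other two. For finite $U,V\subset\K$ put
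$$e_A(U,V)=|\{(u,w)\in U\times V:w-u\in A\}|.$$

\begin{proposition}\label{p:graph}
For every $\eps\in(0,1)$ there is $\gamma\in(0,\eps)$ such that the following holds for all $\omega\ge1$ and $N\ge2$. Let $A$ be reduced with $|A|\le N$. Let $Q,R\subset\K^\times$ and $U,V\subset\K$ be nonempty sets of size at most $N^\omega$. Suppose that $|Q|\le K|R|$ and that $|Q\cap aR|\ge N^{-\gamma}|R|$ for all $a\in A$. Then
$$e_A(U,V)\ll_{\eps,\omega}N^\eps\big(|U|+|V|+K\min\{|U|,|V|\}\big).$$
\end{proposition}

\begin{proof}
Since $e_A(U,V)=e_A(-V,-U)$, it is enough to prove that $e_A\ll_{\eps,\omega}N^\eps(|V|+K|U|)$, where $e_A=e_A(U,V)>0$. Put
$$J=\lceil96/\eps\rceil,\qquad\gamma=\eps2^{-J}/102,\qquad\eta=\eps2^{-J}/(60\omega).$$
Let $(Y,X+Y)$ be a uniformly random pair counted by $e_A$. Given $(X,Y)$, let $W_1,W_2,\dots$ be independent and uniform on $\{r\in R:Xr\in Q\}$. The numbers $s(j)=H(X|Y,XW_1\cdots W_j)$ lie in $[0,\log N]$. So there is a power of two $m<2^J$ with $s(2m)-s(m)\le J^{-1}\log N$.

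Put $Z=W_1\cdots W_m$ and $Z'=W_{m+1}\cdots W_{2m}$, and consider
$$z=(Y,XZZ'),\qquad\ell:\ y=ZZ'(X+Y-x).$$
Given $z$, the slope of $\ell$ is a fixed multiple of $1/X$. As $A$ is reduced, $(z,\ell)$ is a random incidence, and $\rho(\la|z)=\rho(X|z)$. We estimate the three terms of $\Psi$.

First, $H(z,\ell)\le(2+2m)\omega\log N$.

Second, $I(X,Y,Z';Z)\le I(X;W_1,\dots,W_m)\le m\gamma\log N$. Therefore
$$H(X|z,Z)=H(X|Y,XZ',Z)\ge s(m)-m\gamma\log N.$$
The same bound holds for $H(X|z,XZ)=H(X|Y,XZ,Z')$, while $H(X|z)=s(2m)$. Using $Z$ and a trivial $\Theta$ in (\ref{f:rho}), we obtain
$$\rho(\la|z)\le(2/J+2m\gamma+\eta m\omega)\log N.$$

Third, $\Ex P(z|\ell)$ is at most the best probability of guessing $X$ from $\ell$, and $\Ex P(\ell|z)$ is at most the best probability of guessing $X$ from $z$. Compare the distribution of $(X,Y,W_1,\dots,W_{2m})$ with the one in which the $W_i$ are uniform on $R$ and independent of each other and of $(X,Y)$. The former is supported on the event $XW_1\in Q$, and is pointwise at most $N^{2m\gamma}$ times the latter. Under the latter, a guess of $X$ from $(X+Y,W_1,\dots,W_{2m})$ is correct with probability at most $|V|/e_A$. A guess from $(Y,XW_1,W_2,\dots,W_{2m})$ is correct, with $XW_1\in Q$, with probability at most $|U||Q|/(e_A|R|)$. By Jensen's inequality,
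$$\Ex\min\{\iota(z|\ell),\iota(\ell|z)\}\ge-\log\Ex\big(P(z|\ell)+P(\ell|z)\big)\ge\log\frac{e_A}{|V|+K|U|}-2m\gamma\log N.$$

Now Theorem \ref{t:inc} gives
$$\log\frac{e_A}{|V|+K|U|}\le\Big(\frac{32}J+34m\gamma+20\eta m\omega\Big)\log N+O_\eta(1)\le\eps\log N+O_\eta(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ES}]
Apply Proposition \ref{p:graph} with $R=C$, $Q=AC$, $U=B$, $V=A+B$ and $\omega=2$. We get
$$|A||B|\ll_\eps N^\eps\Big(|A+B|+\frac{|AC|}{|C|}|B|\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BW}]
We may assume that $N=|A|$ is large. Take $\gamma$ from Proposition \ref{p:graph}, applied with $\eps/10$ in place of $\eps$.

Put $C_1=A$. Suppose that $C_j$ is defined and that $\E^\times(C_j,Z)>|C_j|^{4/3}|Z|$ for some $Z\subset\K^\times$ with $|Z|\le N^2$. Then Lemma \ref{l:sym} with $T=|C_j|^{4/3}$ gives a nonempty $A_j\subseteq C_j$ and sets $Q_j,R_j$ such that
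$$N^{-\gamma}\le K_j:=|Q_j|/|R_j|\le N^\gamma|A_j|^2|C_j|^{-4/3}.$$
Put $C_{j+1}=C_j\setminus A_j$ and repeat. When the process stops, after $m$ steps, put $C=C_{m+1}$ and $B=A_1\sqcup\dots\sqcup A_m$.

In (\ref{f:D}), for a subset of $A$, we may assume $\tau\le\min\{N,|Z|\}$. If $|Z|>N^2$, then (\ref{f:D}) holds trivially with $D=1$, and the same is true in the multiplicative case. So only sets with $|Z|\le N^2$ matter.

For all such $Z\subset\K^\times$ we have $\E^\times(C,Z)\le|C|^{4/3}|Z|$. Hence $\E^\times(C,A)\le N^{7/3}$. Also
$$\tau^3|\{s:|C\cap sZ|\ge\tau\}|\le|Z|\,\E^\times(C,Z)\le|C|^{4/3}|Z|^2,$$
so $D^\times(C)\le N^{1/3}$.

We turn to $B$. Since $|A_j|\ge N^{-\gamma}|C_j|^{2/3}$, each step lowers $|C_j|^{1/3}$ by at least $N^{-\gamma}/3$. Thus $m\le3N^{1/3+\gamma}$. Moreover,
$$\sum_jK_j\le N^\gamma|B|^{2/3}\sum_j\frac{|A_j|}{|C_j|}\ll N^\gamma|B|^{2/3}\log N.$$
Apply Proposition \ref{p:graph} to each $A_j$ and add the results. For $|U|,|V|\le N^3$ we obtain
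\begin{equation}\label{f:eB}
e_B(U,V)\le\Lambda\max\big\{N^{1/3}|U|,\ N^{1/3}|V|,\ |B|^{2/3}\min\{|U|,|V|\}\big\},\qquad1\le\Lambda\ll_\eps N^{\eps/3}.
\end{equation}

Take $U=-Z$ and $V=\{s:|B\cap(Z+s)|\ge\tau\}$, and write $e_B=e_B(U,V)\ge\tau|V|$. Let $a\le b$ be the numbers $|U|,|V|$ in increasing order. Trivially $e_B\le ab$ and $e_B\le|B|a$. If $e_B\le\Lambda N^{1/3}b$, then multiplying these three bounds gives $e_B^3\le\Lambda N^{1/3}|B|a^2b^2$. Otherwise $e_B\le\Lambda|B|^{2/3}a$, and then $e_B^3\le\Lambda^2|B|^{4/3}a^2b^2$. In both cases
$$\tau^3|V|\le e_B^3/|V|^2\le\Lambda^2N^{1/3}|B||Z|^2.$$
Hence $D^+(B)\le\Lambda^2N^{1/3}$.

Now let $Z=A$, so that $|U|=N$, $\tau\le N$ and $e_B\le N^2$. The three terms of (\ref{f:eB}) lead to three cases. In the first, $e_B\le\Lambda N^{4/3}$. In the second, $\tau\le\Lambda N^{1/3}$. In the third, $\tau\le\Lambda N^{2/3}$ and $e_B\le\Lambda N^{5/3}$. In each case $\tau^2|V|\le\tau e_B\le\Lambda^2N^{7/3}$. Summing over dyadic $\tau$ gives $\E^+(B,A)\ll_\eps N^{7/3+\eps}$.

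It remains to check optimality, for which we use the construction of \cite{BW}. In characteristic zero let $P=\{1,\dots,g^2\}$. In characteristic $p$ let $g$ be a power of $p$ and let $P$ be an additive subgroup of $\F_p[t]$ of order $g^2$. Put
$$A=\{t^j(1+ti):1\le j\le g,\ i\in P\},$$
with $t=2$ in the case of $\Q$. This is a reduced set with $N=g^3$ elements. In any partition of $A$ one part $A'$ has at least $N/2$ elements. Call the sets with fixed $j$ rows, and those with fixed $i$ columns.

The Cauchy--Schwarz inequality, applied in each row, gives $\E^+(A')\gg g^7$. Since $|AA|\le2g^5$, it also gives $\E^\times(A')\gg g^7$.

Some row $j$ contains at least $g^2/2$ elements of $A'$. Take $Z=t^{j+1}(P-P)$ and $\tau=g^2/2$ in (\ref{f:D}). All $g^2$ elements $s$ of that row are counted, so $D^+(A')\gg g$.

At least $g^2/4$ columns contain at least $g/4$ elements of $A'$. Take $Z=\{t^j:|j|\le g\}$ and $\tau=g/4$. All elements of these columns are counted, so $D^\times(A')\gg g$. As $g^7=N^{7/3}$ and $g=N^{1/3}$, the proof is complete.
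\end{proof}

\section{Further remarks}

The last example does not use Conjecture \ref{c:V}. It shows that for integers, and hence for reals, the exponent in the decomposition for $D^+$ and $D^\times$ cannot be lower than $1/3$. The bound given in \cite{Sh} was $1/4$.

Theorem \ref{t:ES} and the energy bound of Theorem \ref{t:BW} hold for rational functions in any number of variables, with the same constants. Indeed, for large $D$ the substitution $t_i\mapsto t^{D^i}$ keeps a given finite set reduced and creates no new coincidences among its sums and products. In particular, (\ref{f:ES}) holds for every finite set of nonzero reals with pairwise irrational ratios that lies in a purely transcendental extension of $\Q$.

Two natural questions remain open. The first is whether Corollary \ref{c:Fq} holds for all $\eps$ in a fixed characteristic. Our proof needs large characteristic only in Steps 2 and 3 of Proposition \ref{p:list}. The second is whether Conjecture \ref{c:V} can be removed from Theorem \ref{t:Z}. It is used only to bound the size of the set $F\subset\Q$ given by Proposition \ref{p:str}. Any unconditional bound for that size in terms of $R$ and $L$ would prove (\ref{f:ES}) for the integers.

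\end{document}
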